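\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}

\title{Multiplicity and limit shapes for the isotropic $L_{p}$ Minkowski problem in the supercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the isotropic $L_p$-Minkowski problem on $\Sp^n$ for very negative $p$. For curves, Andrews showed that there are about $\sqrt{|p|}$ solutions, with the regular polygons as limits. We prove that in every dimension $n\ge2$ there are at least $\exp(|p|^{\gamma_n})$ pairwise non-congruent solutions, for some $\gamma_n>0$. We also determine, up to a nondegeneracy condition, the polytopes which are limits of solutions as $p\to-\infty$: they are those whose facets touch the unit sphere at their centroids. The solutions come from a min-max argument for a constrained curvature image iteration, and a Pohozaev identity removes the constraint.
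\end{abstract}
\maketitle

\section{Introduction}

The $L_p$-Minkowski problem of Lutwak \cite{Lutwak} asks for a convex body with prescribed $L_p$ surface area measure. Let $\Omega\subset\R^{n+1}$ be a convex body with the origin in its interior and support function $\sigma$, and write $A[\sigma]=\nabla^2\sigma+\sigma\,\mathrm{Id}$ on $\Sp^n$. For constant data the problem reads
\begin{equation}\label{Lp}
\det A[\sigma]=\sigma^{p-1}.
\end{equation}
For $p<1$ its solutions are the self-similar solutions of the flow by the power $\alpha=1/(1-p)$ of Gauss curvature.

The sphere is the only solution for $-n-1<p<1$, by Brendle-Choi-Daskalopoulos \cite{BCD}. Rajpal \cite{Rajpal}, Wan \cite{Wan} and Liu-Lu \cite{LiuLu} recently proved that it is also the only solution for $p$ slightly below the affine exponent $-n-1$. For curves, Andrews \cite{Andrews03} described the whole supercritical range $p<-2$. Besides the circle there is one solution, up to rotation, for each integer $3\le k<\sqrt{2-p}$, and it tends to a regular $k$-gon as $p\to-\infty$. We are concerned with the counterpart of this description in higher dimensions.

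\begin{problem}
Let $n\ge2$. How many solutions does \eqref{Lp} have when $p$ is very negative, and which shapes do they approach as $p\to-\infty$?
\end{problem}

Andrews \cite{Andrews00} constructed non-spherical solutions with irreducible symmetry, and Andrews-Rajpal \cite{ABGCF} did so for every closed group which is not transitive on $\Sp^n$. Liu-Lu \cite{LiuLu} and Gao-Wan \cite{GaoWan} found branches bifurcating from the sphere. The closest work to ours is that of Du-Wang-Zhu \cite{DWZ}, who showed that every regular polytope circumscribed about the unit sphere is a limit of solutions. These constructions distinguish solutions by a symmetry group or by the degree of a spherical harmonic. Our main result shows that the solution set is much larger than the case of curves suggests.

\begin{theorem}\label{count}
Let $n\ge2$. There are $\gamma_n>0$ and $p_n<0$ such that for every $p<p_n$, equation \eqref{Lp} has at least $\exp(|p|^{\gamma_n})$ pairwise non-congruent smooth solutions. They can be chosen so that any two are at Hausdorff distance at least $1/|p|$, even after an orthogonal transformation.
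\end{theorem}

At this resolution the form of the bound is correct. Solutions lie in a fixed ball \cite{Rajpal}, so by Bronshtein's entropy estimate \cite{Bronshtein} no more than $\exp(C_n|p|^{n/2})$ of them can be $1/|p|$-separated.

Behind \cref{count} is a correspondence between solutions and polytopes. Let $B$ be the unit ball and $v(\Omega)=(V(\Omega)/V(B))^{1/(n+1)}$. For a configuration $u=(u_1,\dots,u_m)\in(\Sp^n)^m$ set
\[
P(u)=\{x:\ip{x}{u_i}\le1\text{ for all }i\},\qquad w(u)=v(P(u)).
\]
Lindel\"of \cite{Lindelof} showed that $P(u)$ has the least isoperimetric ratio among polytopes with these normals, and that the facets of an optimal polytope touch its insphere at their centroids. We call $P(u)$ a \emph{Lindel\"of polytope} if it is bounded, the $u_i$ are distinct, and each $u_i$ is the centroid of its facet. The last condition says that $u$ is a critical point of $w$. The polytope is \emph{nondegenerate} if $w$ is $C^2$ near $u$ and the kernel of its Hessian consists only of the infinitesimal rotations.

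\begin{theorem}\label{limits}
Let $n\ge1$.
\begin{enumerate}
\item Every sequence of solutions of \eqref{Lp} with $p\to-\infty$ has a subsequence converging to a convex body $\Omega\supset B$ whose outer normal $\nu$ satisfies
\begin{equation}\label{centred}
\int_{\partial\Omega}\varphi(\nu(x))\,(x-\nu(x))\,d\mathcal H^n(x)=0\qquad\text{for all }\varphi\in C(\Sp^n).
\end{equation}
In particular, if $\Omega$ is a polytope then it is a Lindel\"of polytope.
\item Conversely, for every nondegenerate Lindel\"of polytope $P$ there are solutions $\Omega_p$, defined for all sufficiently negative $p$, with $\Omega_p\to P$ as $p\to-\infty$.
\end{enumerate}
\end{theorem}

No symmetry is assumed here. For local minima of $w$ we can drop nondegeneracy and give an explicit range of $p$, which is what the count requires. Call $u$ \emph{$\epsilon$-regular} if $|u_i-u_j|\ge\epsilon$ for $i\ne j$ and $P(u)\subset\epsilon^{-1}B$. Let $G\subset O(n+1)$ be a finite group, possibly trivial, which also acts on $\{1,\dots,m\}$. Let $\cE$ be the manifold of configurations with $u_{\gamma i}=\gamma u_i$ for all $\gamma\in G$.

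\begin{defn}
An \emph{$\epsilon$-well} is a non-empty compact set $\cW\subset\cE$ of $\epsilon$-regular configurations such that $w\ge\min_{\cW}w+\epsilon$ on the boundary of $\cW$ in $\cE$.
\end{defn}

\begin{theorem}\label{wells}
There is $C_n\ge1$ with the following property. If $0<\epsilon\le1/2$, $\cW$ is an $\epsilon$-well and $p\le-\epsilon^{-C_n}$, then \eqref{Lp} has a $G$-invariant solution within Hausdorff distance $\epsilon$ of $P(u)$, for some $u\in\cW$ with $w(u)\le\min_{\cW}w+\epsilon$.
\end{theorem}

The normals of a regular polytope form a one-point well, so this recovers the theorem of Du-Wang-Zhu quoted above. It also brings in the classical isoperimetric problem for polytopes \cite{Lindelof,Goldberg}.

\begin{corollary}\label{roundest}
For every $m\ge n+2$ there are solutions $\Omega_p$ whose distance to the set of $m$-facet polytopes of least isoperimetric ratio tends to zero as $p\to-\infty$.
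\end{corollary}

The starting point of the proofs is that the Gaussian entropy $Z_1$ of \cite{ABGCF,Rajpal} becomes a power of the isoperimetric ratio as $p\to-\infty$. A polytope in a well is a saddle for this ratio: moving its facets raises the ratio, while rounding it lowers the ratio. We confine the surface area measure near a movable finite set, find a critical point under this constraint, and then show that the Lagrange multiplier is zero. The idea of confining a concentrating solution and checking afterwards that the confinement is inactive comes from del Pino-Felmer \cite{dPF}. Our deformation combines the curvature image iteration studied by Ivaki \cite{Ivaki} with Lloyd's algorithm \cite{Lloyd}. The estimate of the multiplier uses a lower bound for the maximal correlation of the kind found in Santambrogio's work on moment measures \cite{Santambrogio}.

The exponent $\gamma_n$ which we obtain is small and surely not optimal. We do not decide whether every degenerate Lindel\"of polytope is a limit, and we do not address the exact range of uniqueness.

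\section{Notation and preliminary results}

Put $q=-p$ and $r=q/(q+1)$. Let $\mu$ be the rotation invariant probability measure on $\Sp^n$. Integrals without an indicated measure are taken with respect to $\mu$, and $\|f\|_s=(\int f^s)^{1/s}$. Support functions are extended homogeneously of degree one. Constants $c,C>0$ depend only on $n$.

We use the following facts from \cite[Chapters 4, 7 and 8]{Schneider}. For continuous $\varphi$, the integral $\int_{\partial\Omega}\varphi(x,\nu(x))\,d\mathcal H^n$ depends continuously on the convex body $\Omega$. Call a probability measure $\omega$ on $\Sp^n$ \emph{balanced} if it has barycentre zero and is not supported in a great subsphere. By Minkowski's theorem there is a convex body $\Omega_\omega$, unique up to translation and continuous in $\omega$, whose surface area measure is $(n+1)V(\Omega_\omega)\,\omega$. Its support function satisfies $\int\sigma\,d\omega=1$. Minkowski's first inequality gives
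\begin{equation}\label{I}
I(\omega):=v(\Omega_\omega)=\max_L\frac{v(L)}{\int\sigma_L\,d\omega},
\end{equation}
the maximum being over convex bodies $L$. The number $I(\omega)\ge1$ is the normalized isoperimetric ratio of $\Omega_\omega$.

We identify a density $f$ with the measure $f\mu$. If $f$ is positive and Lipschitz, then by Caffarelli \cite{Caffarelli} the support function of $\Omega_f$ is $C^2$ and
\begin{equation}\label{MA}
\det A[\sigma]=I(f)^{n+1}f.
\end{equation}
By Schauder theory, positive solutions of \eqref{Lp} are then smooth. Our functional is
\[
Z(f)=I(f)\,\|f\|_r ,
\]
which equals $Z_1(\Omega_f)^{1/(r(n+1))}$ in the notation of \cite{Rajpal}.

\begin{lemma}\label{stability}
Let $P$ be a convex body with $B\subset P\subset\epsilon^{-1}B$. Let $\omega$ be balanced, with $\int\sigma_P\,d\omega\le1+\eta$ and $I(\omega)\le(1+\eta)v(P)$. Then a translate of $\Omega_\omega$ lies within Hausdorff distance $C\epsilon^{-2}\eta^{1/(n+1)^2}$ of $P$, provided this number is less than $1$.
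\end{lemma}

\begin{proof}
Put $\Omega=\Omega_\omega$, $\theta=\int\sigma_P\,d\omega$ and $\kappa=v(P)/v(\Omega)$. By \eqref{I} we have $\kappa\le\theta$, so both numbers are within $\eta$ of $1$. Let $t$ be the largest number such that $\Omega$ contains a translate of $tP$. Diskant's inequality \cite[Section 7.2]{Schneider} states, in this normalization, that
\[
\big(\theta^{1/n}-t\kappa^{(n+1)/n}\big)^{n+1}\le\theta^{(n+1)/n}-\kappa^{(n+1)/n}.
\]
So after a translation $\Omega\supset P':=(1-C\eta^{1/(n+1)})P\supset\frac12B$, and $V(\Omega\setminus P')\le C\eta^{1/(n+1)}\epsilon^{-n-1}$. If $y\in\Omega$ has distance $d\le1$ from $P'$, the convex hull of $y$ and $\frac12B$ contains a ball of radius $\epsilon d/8$ disjoint from $P'$. Comparing volumes gives the bound on $d$.
\end{proof}

For an $\epsilon$-regular configuration $u$ set
\[
\psi_u(z)=1-\max_i\ip{z}{u_i},
\]
and let $\cC_i\subset\Sp^n$ be the cell on which the maximum is attained at $i$. On $\cC_i$ we have $|z-u_i|^2=2\psi_u$. Since $z/(1-\psi_u(z))\in P(u)$ and $\sigma_{P(u)}(u_i)=1$,
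\begin{equation}\label{psi}
1-\psi_u\ge\epsilon,\qquad 1+\psi_u\le\sigma_{P(u)}\le1+\epsilon^{-1}\sqrt{2\psi_u}.
\end{equation}
If $|u_i'-u_i|\le t\le\epsilon/2$ for all $i$, comparing gauges gives
\begin{equation}\label{wLip}
|w(u')-w(u)|\le2\epsilon^{-2}t.
\end{equation}
Let $F_i$ be the facet of $P(u)$ with normal $u_i$ and let $\bar x_i$ be its centroid. The first variation of the volume in a direction $(Y_i)$ with $Y_i\perp u_i$ is
\begin{equation}\label{dV}
dV(Y)=-\sum_i|F_i|\ip{\bar x_i}{Y_i}.
\end{equation}
Finally, let $b(u)$ be the system of vectors $b_i=|F_i|u_i/|\partial P(u)|$. Then $\sum b_i=0$, $\sum|b_i|=1$ and $I(\sum|b_i|\delta_{u_i})=w(u)$.

\section{Limits of solutions}

\begin{proof}[Proof of \cref{limits}(1)]
By \cite[Theorem 1.2]{Rajpal}, every solution with $p<-n-1$ satisfies $C^{-1}\le\sigma\le C$. So a subsequence converges to a convex body $\Omega$, and the areas $\int\sigma^{p-1}$ stay bounded. This forces $\sigma_\Omega\ge1$. The densities $\sigma^{p-1}$ tend to zero locally uniformly on $\{\sigma_\Omega>1\}$. Hence $\ip{x}{\nu(x)}=1$ almost everywhere on $\partial\Omega$.

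For a $C^1$ vector field $Y$ on $\Sp^n$, a solution satisfies
\[
\int\ip{\nabla\sigma}{Y}\det A[\sigma]=\frac1p\int\ip{\nabla\sigma^p}{Y}=-\frac1p\int\sigma^p\operatorname{div}Y.
\]
The right side tends to zero. The left side is a fixed multiple of the integral of $\ip{x}{Y(\nu)}$ over the boundary of the solution. Therefore $\int_{\partial\Omega}\ip{x}{Y(\nu)}\,d\mathcal H^n=0$. Taking $Y(z)=\varphi(z)(e-\ip{e}{z}z)$ with $e\in\R^{n+1}$ gives \eqref{centred} for $\varphi\in C^1$, and then for all continuous $\varphi$.
\end{proof}

\section{Entropy under a concentration constraint}\label{constraint}

Fix $G$, $\cE$ and $0<\epsilon\le1/2$. In this section and the next, $s\lesssim t$ means $s\le\epsilon^{-C}t$, and $O(t)$ denotes a quantity whose absolute value is $\lesssim t$. We work with parameters
\begin{equation}\label{parameters}
\eta\le\epsilon^{C_0},\qquad\tau\le\eta^3,\qquad q\ge\tau^{-2},\qquad\delta=\eta^{1/(2(n+1)^2)}.
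\end{equation}
Here $C_0=C_0(n)$ is taken large compared with the finitely many exponents $C$ which occur, and these do not depend on $C_0$.

A pair $(f,u)$ is \emph{admissible} if $u\in\cE$ is $\epsilon$-regular and $f$ is a continuous $G$-invariant probability density with
\[
\int zf=0,\qquad f\le q^{3n},\qquad\int\psi_uf\le\tau.
\]
It is a \emph{state} if in addition $I(f)\le w(u)+\eta$. For an admissible pair, \eqref{psi} gives $\int\sigma_{P(u)}f\le1+\epsilon^{-1}\sqrt{2\tau}$. With \eqref{I} and the bound on $f$, this yields
\begin{equation}\label{compare}
w(u)\le I(f)+O(\sqrt\tau),\qquad q^{-3n/q}I(f)\le Z(f)\le I(f).
\end{equation}

Define $a=a(f,u)$ by $a_i=\int_{\cC_i}zf$. Then $\sum a_i=0$, and for every configuration $u'$,
\begin{equation}\label{Lloyd}
\int\psi_{u'}f\le1-\sum_i\ip{a_i}{u_i'},\quad\text{with equality if }u'=u.
\end{equation}
In particular $\sum|a_i|\ge1-\tau$. Put $\beta(f,u)=a/\sum|a_i|$ and $\hat a_i=a_i/|a_i|$. Jensen's inequality gives $\int\sigma_Lf\ge\sum\sigma_L(a_i)$ for every $L$. So by \eqref{I},
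\begin{equation}\label{Jensen}
\beta(f,u)=b(\bar u)\quad\Longrightarrow\quad Z(f)\le\frac{w(\bar u)}{1-\tau}.
\end{equation}

\begin{lemma}\label{state}
For a state $(f,u)$, a translate of $\Omega_f$ lies within distance $\delta$ of $P(u)$. Moreover $|a_i|\ge\ip{a_i}{u_i}\gtrsim1$ and $|\hat a_i-u_i|\lesssim\sqrt\tau$ for all $i$.
\end{lemma}

\begin{proof}
The first claim follows from \cref{stability}. In that position $\Omega_f\supset(1-\delta)B$ and $\sigma(u_i)\le1+\delta$. Let $x\in\partial\Omega_f$ make an angle at most $\epsilon/20$ with $u_i$. Then $|x|\le(1+\delta)/\cos(\epsilon/20)$, and each normal $z$ at $x$ has $\ip{x}{z}\ge1-\delta$. So $z$ makes an angle at most $\epsilon/10$ with $x$, and $z\in\cC_i$. These points $x$ have total area at least $c\epsilon^n$, whence $\int_{\cC_i}f\gtrsim1$. By \eqref{psi}, $\ip{a_i}{u_i}\ge\epsilon\int_{\cC_i}f$. The component of $a_i$ orthogonal to $u_i$ has length at most $\int\sqrt{2\psi_u}\,f\le\sqrt{2\tau}$.
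\end{proof}

Let $(f,u)$ be a state, and let $\sigma$ be the support function of $\Omega_f$ in the position of \cref{state}. Consider the positive functions of the form
\begin{equation}\label{phi}
\phi(z)=\sigma(z)+\ip{x}{z}+\lambda(\psi_u(z)-\tau),\qquad x\in\R^{n+1},\quad\lambda\ge0.
\end{equation}

\begin{lemma}\label{improve}
There is a unique function $\phi$ of the form \eqref{phi} which minimizes $\int\phi^{-q}$. Put $g=g(f,u)=\phi^{-q-1}/\int\phi^{-q-1}$.
\begin{enumerate}
\item We have $|x|+\lambda\tau=O(\delta)$ and $\min\phi=1+O(\delta)$.
\item The pair $(g,u)$ is admissible, and $\int\psi_ug=\tau$ if $\lambda>0$. The density $g$ depends continuously on $(f,u)$ in the uniform norm, and its Lipschitz constant is bounded in terms of $n$ and $q$.
\item For $0<s<1$ the density $f_s=(1-s)f+sg$ satisfies $I(f_s)\le I(f)/(1-s)$ and $Z(f_s)\ge Z(f)$. The last inequality is strict unless $g=f$.
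\end{enumerate}
\end{lemma}

\begin{proof}
Positivity of $\phi$ at the points $u_i$ implies that the ball of radius $\lambda\tau$ about $-x$ lies in $(1+\delta)P(u)$. So $|x|+\lambda\tau\le2/\epsilon$, and both $\phi$ and its Lipschitz constant are at most $q$. Let $\phi_0=\min\phi$. Then $\phi\le(1+\frac1{q+1})\phi_0$ on a cap of radius $\phi_0/(q(q+1))$, so
\begin{equation}\label{cap}
\int\phi^{-k}\ge c\,q^{-2n}\phi_0^{\,n-k}\qquad\text{for }k=q,\ q+1.
\end{equation}
Thus $\int\phi^{-q}\to\infty$ as $\phi_0\to0$, and a minimizer exists. It is unique by strict convexity. The family \eqref{phi} does not depend on the position of $\Omega_f$ and is preserved by $G$, so the minimizer is $G$-invariant.

The minimizer satisfies $\int\phi^{-q}\le\int\sigma^{-q}\le(1-\delta)^{-q}$. By \eqref{cap} we get $\phi_0\ge1-2\delta$, and then $g\le Cq^{2n}\le q^{3n}$. Evaluating at the $u_i$ again, the ball of radius $\lambda\tau$ about $-x$ lies in $3\delta P(u)$. This proves (1).

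The first order conditions in $x$ and $\lambda$ are $\int zg=0$ and $\int(\psi_u-\tau)g\le0$, with equality if $\lambda>0$. Continuity follows from uniqueness, since $(x,\lambda)$ is bounded and $\phi\ge1/2$. This proves (2).

For (3), note that $\int\phi f\le\int\sigma f=1$ and $\int\phi g=\int\sigma g$. The reverse H\"older inequality gives $\int\phi f\ge\|\phi\|_{-q}\|f\|_r$, with equality exactly when $f=g$. Hence
\[
\frac{\|g\|_r}{\int\sigma g}=\frac1{\|\phi\|_{-q}}\ge\|f\|_r,
\]
strictly unless $f=g$. Since $\|\cdot\|_r$ is concave, $\|f_s\|_r\ge\|f\|_r\int\sigma f_s$. By \eqref{I} we have $I(f_s)\ge I(f)/\int\sigma f_s$, and the product of these two inequalities is $Z(f_s)\ge Z(f)$. Finally $\int\sigma_Lg\ge0$ for every $L$, so \eqref{I} gives $I(f_s)\le I(f)/(1-s)$.
\end{proof}

Suppose now that $g(f,u)=f$. Translate $\Omega_f$ by $x$, so that $\phi=\sigma+\lambda(\psi_u-\tau)$. Then $\int\phi f=1$, and
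\begin{equation}\label{decay}
f\le q^{3n}(\phi_0/\phi)^{q+1},\qquad f\,\nabla\phi=-\frac1q\nabla(f\phi).
\end{equation}

\begin{lemma}\label{solution}
If $g(f,u)=f$ and $\lambda=0$, then \eqref{Lp} has a $G$-invariant solution within distance $O(\delta)$ of $P(u)$.
\end{lemma}

\begin{proof}
By \eqref{MA}, $\det A[\sigma]=\kappa\sigma^{-q-1}$ with $\kappa=I(f)^{n+1}\phi_0^{q+1}\max f$. Hence $t\sigma$ solves \eqref{Lp} for $t=\kappa^{-1/(n+q+1)}$. Since $1\le I(f)\le2/\epsilon$, $1\le\max f\le q^{3n}$ and $\phi_0=1+O(\delta)$, we have $t=1+O(\delta)$.
\end{proof}

The next lemma is the key estimate. It shows that a fixed point concentrates at the scale $1/q$, well inside the constraint.

\begin{lemma}\label{multiplier}
If $g(f,u)=f$ and $\hat a=u$, then $\lambda=0$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_u$ and $\chi=1-\psi=\cos\theta$, where $\theta<\pi/2$ is the distance to the nearest $u_i$. The function $\chi$ is a positive support function, so $\Delta\chi\ge-n\chi$ and $\Delta\chi^2\ge-2n$ in the sense of distributions. By \eqref{decay},
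\[
\int f\chi\ip{\nabla\phi}{\nabla\psi}=-\frac1{2q}\int f\phi\,\Delta\chi^2\le\frac nq.
\]
The contribution $\lambda\int f\chi|\nabla\psi|^2$ to the left side is non-negative and may be dropped.

On $\cC_i$ put $y=z/\cos\theta-u_i\in u_i^\perp$, so that $|y|=\tan\theta$. Let $\bar X$ be the projection to $u_i^\perp$ of the boundary point $X=\sigma z+\nabla\sigma$. Since $\nabla\psi=z\cos\theta-u_i$, we have $\ip{\nabla\sigma}{\nabla\psi}=\ip{\bar X}{y}-\sigma\sin\theta\tan\theta$. Therefore
\begin{equation}\label{Pohozaev}
\sum_i\int_{\cC_i}\ip{\bar X}{y}\,\chi f\le\frac nq+\int\sigma f\sin^2\theta .
\end{equation}

We bound the left side from below. Fix $i$, and let $\mathbb P$ and $\mathbb E$ refer to the probability measure on $\cC_i$ proportional to $\chi f\mu$. The assumption $\hat a_i=u_i$ says that $\mathbb Ey=0$. The measure $\chi f\mu$ is a multiple of projected surface area. So $\bar X$ is uniformly distributed on a subset of $u_i^\perp$ of volume $(n+1)V(\Omega_f)\ip{a_i}{u_i}\gtrsim1$, and this subset lies in $2\epsilon^{-1}B$. Hence for every unit vector $e\in u_i^\perp$, the density of $\ip{\bar X}{e}$ is at most some $D\lesssim1$.

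Choose a coordinate $y_1$ with $\mathbb E|y_1|\ge\mathbb E|y|/n$. Let $E=\{y_1>0\}$ and $h=\mathbb E[y1_E]=-\mathbb E[y1_{E^c}]$, so that $|h|\ge\mathbb E|y|/(2n)$. Let $E'$ be the event $\{\ip{\bar X}{h}>t\}$, with $t$ chosen so that $\mathbb P(E')=\mathbb P(E)$. Define a random pair $(X',y')$ as follows. With probability $\mathbb P(E)$, draw $X'$ and $y'$ independently from the laws of $\bar X$ given $E'$ and of $y$ given $E$. Otherwise do the same with the complements. The pair has the same marginals as $(\bar X,y)$, and the density bound gives
\[
\mathbb E\ip{X'}{y'}=\big\langle\mathbb E[\bar X\mid E']-\mathbb E[\bar X\mid E'^c],\,h\big\rangle\ge\frac{|h|}{2D}.
\]
Now $\bar X=\nabla H(y)$ for the convex function $H(y)=\sigma(u_i+y)$. With $H^*$ its Legendre transform,
\[
\mathbb E\ip{\bar X}{y}=\mathbb EH^*(\bar X)+\mathbb EH(y)\ge\mathbb E\ip{X'}{y'}\gtrsim\mathbb E|y|.
\]
Since $\chi|y|=\sin\theta$, inserting this in \eqref{Pohozaev} yields
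\begin{equation}\label{absorb}
\int f\sin\theta\lesssim\frac1q+\int f\sin^2\theta.
\end{equation}

By \eqref{psi}, \cref{state} and \cref{improve}(1), we have $\phi\ge1+\psi-O(\delta)$ and $\phi_0\le1+O(\delta)$. On $\{\psi\ge\sqrt\delta\}$ it follows that $\phi/\phi_0\ge1+\sqrt\delta/2$, and then $f\le1/q$ by \eqref{decay}. On the complement $\sin\theta\le2\delta^{1/4}$, so this part of the last integral in \eqref{absorb} is absorbed by the left side. Thus $\int\psi f\le\int f\sin\theta\lesssim1/q$, which gives $\int\psi f<\tau$. By \cref{improve}(2), $\lambda=0$.
\end{proof}

\section{Solutions near a polytope}

Keep the parameters \eqref{parameters}. Let $\cW\subset\cE$ be a compact set of $\epsilon$-regular configurations, let $u^*\in\cW$, and put $w_0=w(u^*)$. Assume that $w\ge w_0-\eta/2$ on $\cW$. Set $\ell=w_0+\eta/4$, and note that $w_0/(1-\tau)<\ell$.

Let $\cX$ be the set of admissible pairs with $u\in\cW$ and $I(f)\le w_0+\eta/2$. It is closed in $C(\Sp^n)\times\cW$ and consists of states. By \eqref{compare}, it contains every admissible pair with $u\in\cW$ and $Z(f)\le\ell$, and
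\begin{equation}\label{trap}
w(u)\le w_0+\eta\qquad\text{on }\cX.
\end{equation}

Define $T_1(f,u)=(f_s,u)$ with $s=\max\{0,1-Z(f)/\ell\}$. If $s>0$, then \cref{improve} gives $I(f_s)\le\ell/\|f\|_r\le w_0+\eta/2$. So $T_1$ maps $\cX$ continuously to itself, and so do the maps obtained by replacing $s$ with $ts$, $0\le t\le1$.

A \emph{recentring} is a continuous map $T_2(f,u)=(f,u')$ of $\cX$ to itself with two properties. It is homotopic to the identity through self-maps of $\cX$ which leave $f$ unchanged, and $\sum\ip{a_i}{u_i'}>\sum\ip{a_i}{u_i}$ unless $u'=u$.

A \emph{deformation} of a set $\mathcal K\subset\cX$ is the end of a homotopy $\mathcal K\times[0,1]\to\cX$ which starts at the inclusion and along which $Z$ never falls below its initial value.

\begin{lemma}\label{minmax}
Let $T_2$ be a recentring, and let $\mathcal K\subset\cX$ be a compact set whose densities are uniformly Lipschitz. Suppose that $\min_{\mathcal K}Z\circ\Gamma\le w_0/(1-\tau)$ for every deformation $\Gamma$ of $\mathcal K$. Then there is $(f,u)\in\cX$ with $g(f,u)=f$ and $u'=u$.
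\end{lemma}

\begin{proof}
Put $T=T_2T_1$. Each iterate $T^j$ is a deformation, and $Z$ is non-decreasing along orbits. So the compact sets $\mathcal K\cap\{Z\circ T^j\le w_0/(1-\tau)\}$ are non-empty and decreasing, and they have a common point. The densities along its orbit are uniformly Lipschitz, so the set $\mathcal L$ of limit points of the orbit is non-empty and compact. It satisfies $T(\mathcal L)\subset\mathcal L$, and $Z$ is a constant less than $\ell$ on it. Thus $s>0$ on $\mathcal L$, and \cref{improve}(3) gives $g=f$ there. Hence $T=T_2$ on $\mathcal L$. At a point of $\mathcal L$ which minimizes $\int\psi_uf$, \eqref{Lloyd} forces $u'=u$.
\end{proof}

The sets $\mathcal K$ will consist of smoothed polytopes. Let $\cS$ be the manifold of $G$-equivariant systems $a=(a_i)$ of non-zero vectors with $\sum a_i=0$ and $\sum|a_i|=1$. Fix a Lipschitz function $k\ge0$ such that $k(\ip{z}{e})$ is a probability density, bounded by $C\tau^{-n/2}$ and supported in $\{\ip ze\ge1-\tau\}$. For $a\in\cS$ with $\hat a\in\cW$ put
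\[
f_a(z)=\sum_i|a_i|\,k(\ip{z}{\hat a_i}).
\]
Then $(f_a,\hat a)$ is admissible and $\beta(f_a,\hat a)=a$.

\begin{proof}[Proof of \cref{wells}]
Take $\eta=\epsilon^{C_0}$, $\tau=\eta^3$ and $C_n=6C_0$, and let $u^*$ minimize $w$ on the well. Put $u'=\hat a(f,u)$, and move each $u_i$ to $u_i'$ along the short geodesic. The numbers $\ip{a_i}{u_i}$ increase along this path, so by \eqref{Lloyd} the constraint on $\int\psi f$ is preserved. By \cref{state}, \eqref{wLip} and \eqref{trap} we have $w<w_0+\epsilon$ along the path, so it does not meet $\partial\cW$. Hence this is a recentring.

Let
\[
\cO=\{a\in\cS:\hat a\in\cW,\ Z(f_a)<\ell\}.
\]
For $a\in\cO$ the pair $(f_a,\hat a)$ lies in $\cX$. So $|a_i|\gtrsim1$, and by \eqref{trap} the configuration $\hat a$ stays in a compact subset of the interior of $\cW$. Therefore $\cO$ is open, its closure in $\cS$ is compact, and $Z(f_a)=\ell$ on $\partial\cO$. By \eqref{Jensen}, $a^*=b(u^*)$ belongs to $\cO$.

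Let $\mathcal K=\{(f_a,\hat a):a\in\overline{\cO}\}$, and let $\Gamma$ be a deformation of $\mathcal K$. Composing the homotopy with $\beta$ joins the inclusion $\overline\cO\to\cS$ to the map $a\mapsto\beta(\Gamma(f_a,\hat a))$. On $\partial\cO$ we have $Z\ge\ell$ throughout, so by \eqref{Jensen} the value $a^*$ is never taken there. The mod $2$ degree at $a^*$ is therefore one, and $a^*$ is attained. By \eqref{Jensen} the hypothesis of \cref{minmax} holds.

We obtain $(f,u)\in\cX$ with $g=f$ and $\hat a=u$. By \cref{multiplier,solution} there is a $G$-invariant solution within distance $O(\delta)\le\epsilon$ of $P(u)$, and $w(u)\le w_0+\epsilon$ by \eqref{trap}.
\end{proof}

\begin{proof}[Proof of \cref{roundest}]
The function $w:(\Sp^n)^m\to[1,\infty]$ is lower semicontinuous, and it is continuous on the open set where $P(u)$ is bounded. At a minimizer the $u_i$ are distinct, since a repeated normal could be moved so as to cut off a vertex. Hence for small $t>0$ the set $\{w\le\min w+t\}$ is an $\epsilon$-well for all small $\epsilon$. Apply \cref{wells} with $\epsilon\to0$. By Lindel\"of's theorem, the minimizers of $w$ give the polytopes of least isoperimetric ratio.
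\end{proof}

For a saddle point of $w$ we keep the centres $u$ in a small box. We then check that a fixed point cannot lie on its wall.

\begin{proof}[Proof of \cref{limits}(2)]
Let $P=P(u^*)$, let $G$ be trivial, and fix $\epsilon$ so that all configurations near $u^*$ are $\epsilon$-regular. Choose a submanifold $\Sigma$ through $u^*$ complementary to the orbit $O(n+1)u^*$. By nondegeneracy it has smooth coordinates $(\xi,\zeta)$ in which
\[
w=w_0+|\xi|^2-|\zeta|^2+o(|\xi|^2+|\zeta|^2),\qquad\zeta\cdot\partial_\zeta w=-2|\zeta|^2+o(|\xi|^2+|\zeta|^2).
\]
Extend $\xi$ and $\zeta$ near $u^*$ so that they are invariant under small rotations. Fix a small $\rho>0$ and set
\[
\cW=\{u\in\Sigma:|\xi|\le3\rho,\ |\zeta|\le\rho\},\qquad\eta=4\rho^2,\qquad\tau=q^{-1/2},
\]
with $q$ large depending on $\rho$. Then $w\ge w_0-\eta/2$ on $\cW$, and \eqref{trap} gives $|\xi|\le5\rho/2$ on $\cX$. It suffices to find a fixed point with $\lambda=0$ for all large $q$. Indeed, \cref{solution} then gives a solution whose distance to $P$ tends to zero with $\rho$.

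\emph{Recentring.} Given $(f,u)\in\cX$, put $L(\tilde u)=\sum\ip{a_i}{\tilde u_i}$. In the coordinates of $\Sigma$, let $u'$ be the nearest point of the convex set $\{|\zeta|\le\rho\}$ to $u+\varsigma\nabla L(u)$. Here $\varsigma>0$ is fixed, and small compared with the reciprocal of a bound for the second derivatives of $L$. Then $L(u')\ge L(u)+|u'-u|^2/(2\varsigma)$. Also $|u'-u|$ is of order at most $\sqrt\tau$ by \cref{state}, so $u'\in\cW$. Decreasing $\varsigma$ to zero gives the homotopy, so this is a recentring. If $u'=u$, then $dL(\zeta\cdot\partial_\zeta)\ge0$ at $u$. If in addition $|\zeta|<\rho$, then $dL$ vanishes on $T_u\Sigma$.

\emph{Linking.} For $a\in\cS$ with $\hat a$ near $u^*$, the vector $d(a)=(|a_i|-|b_i(\hat a)|)_i$ lies in the space
\[
N(\hat a)=\Big\{d\in\R^m:\sum d_i=0,\ \sum d_i\hat a_i=0\Big\}.
\]
This space has dimension $m-n-2$ and varies continuously, so its orthogonal projection $\pi$ to $N(u^*)$ is an isomorphism. Put $\Pi(a)=(\xi(\hat a),\pi d(a))$. If $\Pi(a)=0$, then $a=b(\hat a)$ and $w(\hat a)\le w_0$. Moreover $\Pi$ maps the manifold
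\[
\cS_0=\{a\in\cS:\hat a\in\Sigma,\ \zeta(\hat a)=0,\ |\xi(\hat a)|<3\rho\}
\]
homeomorphically onto an open neighbourhood of $0$. Let $\cO=\{a\in\cS_0:Z(f_a)<\ell\}$. As in the proof of \cref{wells}, $\cO$ is open and relatively compact in $\cS_0$, it contains $b(u^*)$, and $Z=\ell$ on its boundary. The degree argument given there, applied to $\Pi\circ\beta$ at the value $0$, verifies the hypothesis of \cref{minmax}. We obtain $(f,u)\in\cX$ with $g=f$ and $u'=u$.

\emph{The multiplier.} Suppose that $\lambda>0$. By \eqref{decay}, every $C^1$ vector field $Y$ on $\Sp^n$ satisfies
\begin{equation}\label{field}
\int f\ip{\nabla\sigma}{Y}+\lambda\int f\ip{\nabla\psi_u}{Y}=\frac1q\int f\phi\operatorname{div}Y.
\end{equation}
Take $Y(z)=Rz$ with $R$ skew-symmetric. The right side is zero. The first term is a multiple of $\int_{\partial\Omega_f}\ip{x}{R\nu}\,d\mathcal H^n=V(\Omega_f)\operatorname{tr}R=0$. Hence $\sum\ip{a_i}{Ru_i}=0$, so $dL$ vanishes along the orbit of $u$. If $|\zeta|<\rho$, it follows that $dL=0$ at $u$. This means $\hat a=u$, and \cref{multiplier} gives $\lambda=0$. So we must have $|\zeta|=\rho$.

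Suppose that this happens along a sequence $q\to\infty$. Pass to a subsequence for which $u\to\bar u$ and $\Omega_f\to\bar\Omega$. Since $\tau\to0$, the surface area measure of $\bar\Omega$ is supported on the points $\bar u_i$, and by \cref{state} it charges each of them. By \eqref{decay} and $\int\phi f=1$ we have $\phi_0\to1$. On the other hand,
\[
\sigma(u_i)\ge\phi_0+\lambda\tau,\qquad\sum_i\sigma(u_i)\int_{\cC_i}f=\int\sigma f+o(1)=1+o(1).
\]
Therefore $\lambda\tau\to0$ and $\sigma(u_i)\to1$. Thus $\bar\Omega=P(\bar u)$.

Choose fields $Y$, converging in $C^1$, for which $(Y(u_i))_i$ is the vector $\zeta\cdot\partial_\zeta$ at $u$. By \eqref{dV}, the first term of \eqref{field} tends to $-dV(\zeta\cdot\partial_\zeta)/|\partial P(\bar u)|$. This is positive, because $|\zeta|=\rho$ and $|\xi|\le3\rho$. On $\cC_i$ we have
\[
\nabla\psi_u=(z-\ip{z}{u_i}u_i)-\psi_u(z+u_i),\qquad|z-u_i|^2=2\psi_u.
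\]
So the second term of \eqref{field} is $\lambda\,dL(\zeta\cdot\partial_\zeta)\ge0$, up to an error of order $\lambda\tau\to0$. The right side tends to zero, and this is a contradiction.
\end{proof}

\section{Counting solutions}

We now construct exponentially many wells. Their normals lie on circles of latitude, and each circle can be placed in either of two positions.

\begin{proof}[Proof of \cref{count}]
Let $J$ be large and $M=4J^4$. Write $\R^{n+1}=\mathbb C\times\R\times\R^{n-2}$. Let $G$ be generated by the dihedral group of order $2M$ acting on $\mathbb C$ and the sign changes of the other $n-1$ coordinates. Take a pattern $\mathbf k=(k_1,\dots,k_J)\in\{0,1\}^J$, put $k_0=0$, and take latitudes
\[
0=\theta_0<\theta_1<\dots<\theta_J<\theta_{J+1}=\pi/2.
\]
Let $u_{\mathbf k}(\theta)$ consist of $\pm e_3,\dots,\pm e_{n+1}$ and the vectors
\[
\big(\cos\theta_j\,e^{\pi i(2l+k_j)/M},\ \pm\sin\theta_j,\ 0\big),\qquad0\le j\le J,\quad0\le l<M,
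\]
each listed once. There are $m\le CJ^5$ of them. The stabilizer of a vector with $j\ge1$ has a two-dimensional fixed space, and the other stabilizers have one-dimensional fixed spaces. So $\theta_1,\dots,\theta_J$ are local coordinates on $\cE$. Also $P(u_{\mathbf k}(\theta))=Q_{\mathbf k}(\theta)\times[-1,1]^{n-2}$ for a polytope $Q_{\mathbf k}(\theta)\subset\R^3$.

\emph{The wells.} We compare $Q_{\mathbf k}(\theta)$ with the body of revolution
\[
R(\theta)=\{(y,t)\in\mathbb C\times\R:|y|\cos\theta_j+|t|\sin\theta_j\le1,\ 0\le j\le J+1\}.
\]
It lies in the ball of radius $\sqrt2$, and $R(\theta)\subset Q_{\mathbf k}(\theta)\subset\sec(\pi/M)R(\theta)$. With $U(\theta)=V(R(\theta))$, this gives
\begin{equation}\label{revolution}
V(Q_{\mathbf k}(\theta))=U(\theta)+O(J^{-8}),
\end{equation}
with an absolute implied constant.

Let $U_J$ be the minimum of $U$ over $J$ free latitudes, coincidences being allowed. A minimizer with $J-1$ free latitudes has a gap of length at least $\pi/(2J)$. If $z$ is a unit vector at the middle latitude of this gap, the body contains $(1+cJ^{-2})z$ as well as the unit ball. So it contains a ball of radius $cJ^{-2}$ beyond the tangent plane at $z$. Inserting the middle latitude removes this ball, and therefore
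\[
U_{J-1}\ge U_J+cJ^{-6}.
\]

Moving one latitude by $t$ changes $U$ by at most $Ct$. If some gap $\theta_{j+1}-\theta_j$ is at most $J^{-7}$, we can close it and obtain a body with $J-1$ free latitudes. For such $\theta$ and large $J$,
\[
U(\theta)\ge U_{J-1}-CJ^{-7}\ge U_J+\tfrac c2J^{-6}.
\]
Let $\cW_{\mathbf k}$ be the set of $u_{\mathbf k}(\theta)$ with all gaps at least $J^{-7}$. By the last inequality, the minimum $U_J$ is attained in its interior. By \eqref{revolution}, $w\ge\min_{\cW_{\mathbf k}}w+cJ^{-6}$ on its boundary. Distinct normals are at distance at least $cJ^{-11}$, and the polytopes lie in $CB$. So $\cW_{\mathbf k}$ is an $\epsilon$-well for $\epsilon=J^{-24}$.

Take $J=\lfloor|p|^{1/(24C_n)}\rfloor$. For each of the $2^J$ patterns, \cref{wells} gives a solution $\Omega_{\mathbf k}$ within distance $\epsilon$ of a polytope $P_{\mathbf k}$ of $\cW_{\mathbf k}$.

\emph{Distinctness.} Say that $\mathbf k'$ is close to $\mathbf k$ if $O\Omega_{\mathbf k'}$ is within distance $\epsilon$ of $\Omega_{\mathbf k}$ for some $O\in O(n+1)$. Then $OP_{\mathbf k'}$ is within $3\epsilon$ of $P_{\mathbf k}$. By \eqref{psi}, each normal of either of these two polytopes is within $\sqrt{6\epsilon}$ of a normal of the other. Since $4$ divides $M$, the vectors $e_1,\dots,e_{n+1}$ are normals of $P_{\mathbf k'}$. Assign to $\mathbf k'$ the list of the normals of $P_{\mathbf k}$ which are nearest to $Oe_1,\dots,Oe_{n+1}$.

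Suppose that $\mathbf k'$ and $\mathbf k''$ receive the same list. Their orthogonal maps then differ by at most $C\sqrt\epsilon=CJ^{-12}$. So each normal of $P_{\mathbf k'}$ is within $CJ^{-12}$ of a normal of $P_{\mathbf k''}$, and conversely. The gaps are at least $J^{-7}$, so the $j$-th latitudes of the two polytopes correspond to each other. Changing $k_j$ would move the $j$-th ring a distance at least $cJ^{-11}$ from its old position. Hence $\mathbf k'=\mathbf k''$.

Thus at most $m^{n+1}$ patterns are close to a given one, and we can select $2^J/m^{n+1}$ patterns no two of which are close. This number is at least $\exp(|p|^{\gamma_n})$ for $\gamma_n=1/(25C_n)$ and $|p|$ large, and $\epsilon\ge1/|p|$. Finally, by \eqref{Lp} two solutions which are translates of each other coincide. So the selected solutions are pairwise non-congruent.
\end{proof}

\end{document}
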